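\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\G}{\mathcal G}
\newcommand{\T}{\mathcal T}
\newcommand{\MB}{\mathcal M}
\newcommand{\Prob}{\operatorname{Prob}}

\begin{document}

\title{Rank $1$ manifolds with infinite-dimensional Martin boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yau asked for the Martin boundary of the universal cover of a compact rank $1$ manifold of nonpositive curvature. The theorem of Anderson and Schoen in negative curvature, and later results on generic boundary points, suggest that it should be the sphere at infinity. We show that it need not even be finite-dimensional. In every dimension $n\ge4$ we construct a compact rank $1$ manifold for which the Martin boundary contains a Hilbert cube, and hence a copy of every compact metric space. The whole cube is reached by sequences that tend to a single point of the sphere at infinity. Infinite dimensionality persists under all small perturbations of the metric.
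\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the behavior at infinity of Green's functions in nonpositive curvature.

Let $M$ be a Hadamard manifold of dimension $n$ with a base point $p$. Adding the sphere $M(\infty)$ of asymptote classes of rays gives the geometric compactification of Eberlein and O'Neill \cite{EO}. If the Laplacian has a Green's function $G$, one can instead add the limits of the functions $h_y=G(\cdot,y)/G(p,y)$ as $y\to\infty$. These limits form the Martin boundary $\MB$ \cite{Ma}. In negative curvature the two constructions agree.

\begin{theorem}[\cite{AS}]
If the sectional curvature of $M$ lies between two negative constants, then the identity of $M$ extends to a homeomorphism between $M\cup\MB$ and $M\cup M(\infty)$.
\end{theorem}

Ancona \cite{An} derived this from the fact that $G$ is multiplicative along geodesics up to a bounded factor. For symmetric spaces of higher rank the two compactifications differ, but $\MB$ is still an explicit space of finite dimension \cite{GJT}. Manifolds of rank $1$, that is, those having a geodesic without nonzero perpendicular parallel Jacobi fields, are the subject of a problem in Yau's list \cite{Y2}.

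\begin{question}\label{Yau}
Describe $\MB$ when $M$ covers a compact nonpositively curved manifold of rank $1$.
\end{question}

The answer expected in \cite{CFL,Ji} is $M(\infty)$, and there is much evidence for it. The Dirichlet problem at infinity is solvable \cite{Ba2}, and $M(\infty)$ with its harmonic measure is the Poisson boundary \cite{BL}. The works closest to ours are those of Cao, Fan and Ledrappier \cite{CFL} and, in dimension $3$, of Ji \cite{Ji}. They identify a residual subset of $M(\infty)$ with a subset of $\MB$. For finitely supported random walks there are related results in \cite{GGPY,LY}, and a complete description for groups hyperbolic relative to virtually abelian subgroups in \cite{DGGP}.

We prove that Question \ref{Yau} has no finite-dimensional answer in general. Let $\Prob(I)$ be the space of probability measures on a compact interval $I$, with the weak topology. For $\zeta\in M(\infty)$ let $\MB_\zeta\subset\MB$ be the compact set of all limits of $h_{y_i}$ with $y_i\to\zeta$.

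\begin{theorem}\label{main}
For every $n\ge4$ there is a closed smooth $n$-manifold $M/\Gamma$ of nonpositive curvature and rank $1$ with the following properties. On its universal cover $M$ there is a continuous family $K_\theta$ of minimal positive harmonic functions, indexed by a nondegenerate compact interval $I$, such that
\begin{enumerate}
\item the map $\alpha\mapsto\int_IK_\theta\,d\alpha(\theta)$ is a topological embedding of $\Prob(I)$ into $\MB$;
\item its image lies in the closure of the $\Gamma$-orbit of one minimal point of $\MB$;
\item its image lies in $\MB_\zeta$ for one point $\zeta\in M(\infty)$.
\end{enumerate}
A family satisfying (1) and (2) exists for every smooth metric in a $C^2$ neighborhood of the given metric on $M/\Gamma$.
\end{theorem}

\begin{corollary}\label{cor}
For these manifolds every compact metrizable space embeds in $\MB$, and even in $\MB_\zeta$ for a dense set of points $\zeta\in M(\infty)$. In particular $\MB$ has infinite covering dimension. The identity of $M$ extends continuously in neither direction between the two compactifications.
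\end{corollary}

\emph{Remark.} The points of $\MB$ given by measures other than point masses are not minimal, so they are invisible to the Poisson boundary. We do not determine the dimension of the minimal part of $\MB$, nor whether $\MB$ can be infinite-dimensional when $n=3$.
\medskip

Here is the mechanism. Our manifold $M$ contains a convex product $\widetilde V\times\widetilde S$. Two isometries $a,a'$ act on the first factor, and a free group $F=\langle b,b'\rangle$ acts on the second. A Brownian path conditioned to reach $a^La'^{L'}gp$, with $g\in F$, follows the axis of $a$ in the first factor and then turns onto a translate of the axis of $a'$. Meanwhile it reads the word $g$ in the second factor. The place in $g$ where the turn happens is random. It determines the slope with which the path leaves $p$, and so it determines which $K_\theta$ is seen near $p$. We choose the metric outside the product so that postponing the turn past a letter $b$ is rewarded, and postponing it past a letter $b'$ is penalized. By spelling $g$ suitably we can then prescribe the law of the slope.

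Several tools are borrowed. The manifold comes from a warped product surgery along a codimension two submanifold of a hyperbolic manifold, in the spirit of \cite{GT,AbS}. Upper bounds for $G$ use Agmon's method \cite{Ag}. The passage from a boundary Harnack inequality to uniqueness of kernels follows \cite{AS,An}. Exponential tilting goes back to \cite{NS}, and inducing on a neighborhood of a subgroup is used in \cite{DGGP}. Our ratio limit theorem uses the Bernoulli decomposition of Foley and McDonald \cite{FM}, in the way developed by Ignatiouk-Robert \cite{Ig}.

Section 2 recalls what we need about the two boundaries. The manifolds are built in Section 3, and their Green's functions are estimated in Section 4. Section 5 proves a boundary Harnack inequality for tilted Green's functions and constructs the minimal functions. Section 6 identifies sequences that converge to them. In Section 7 we construct the words $g$ and prove Theorem \ref{main}.

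\section{Boundaries at infinity}

\subsection{The geometric boundary}
A divergent sequence $y_i$ converges in the cone topology when the segments $[p,y_i]$ converge to a ray. For a sequence in a closed convex product, this holds if both components converge to ideal points and the ratio of their distances from the base points converges. The limit is determined by these three data. If $M/\Gamma$ is compact of rank $1$, then every $\Gamma$-orbit in $M(\infty)$ is dense \cite{Ba1}.

\subsection{The Martin boundary}
Suppose that $M/\Gamma$ is compact and that $\Gamma$ contains a nonabelian free group. Then the bottom $\lambda_1$ of the spectrum of $-\Delta$ on $M$ is positive \cite{Br}. Hence $G$ exists, and $G(x,y)\to0$ as $d(x,y)\to\infty$. We regard $\MB$ as a compact set of positive harmonic functions, with the topology of locally uniform convergence. The group $\Gamma$ acts on it by $h\mapsto h\circ\gamma^{-1}/h(\gamma^{-1}p)$.

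A positive harmonic function $K$ is \emph{minimal} if every harmonic $u$ with $|u|\le CK$ is a multiple of $K$. By Martin's theorem, every positive harmonic $u$ with $u(p)=1$ is the barycenter of a probability measure on the minimal points of $\MB$.

The letters $c,C$ denote positive constants that may change from line to line, and $\asymp$ means equality up to such a factor. Put $G_1=\min(1,G)$ and $\G(\gamma)=G_1(p,\gamma p)$. The gradient estimate for positive harmonic functions \cite{Y1} gives
\begin{equation}\label{harnack}
G_1(x,y)\le Ce^{Cd(x,x')}G_1(x',y).
\end{equation}

\section{A family of rank $1$ manifolds}

Fix $n\ge4$ and put $m=n-1$. The following fact is well known.

\begin{lemma}\label{tube}
There is a closed hyperbolic $(n-2)$-manifold $(V,g_V)$ such that, for every $\rho>0$, some closed hyperbolic $n$-manifold contains the tube $\{r\le\rho\}\subset V\times\mathbb R^2$ with the metric
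\begin{equation}\label{hyptube}
dr^2+\cosh^2r\,g_V+\sinh^2r\,d\varphi^2 .
\end{equation}
\end{lemma}

\begin{proof}
Realize $\mathbb H^n$ by the form $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. The isometries with entries in $\mathbb Z[\sqrt2]$ that are congruent to the identity modulo $3$ form a torsion-free cocompact lattice $\Gamma_1$ \cite{Bo}. Let $\Gamma_i\subset\Gamma_1$ be the subgroup of finite index that fixes the last two basis vectors modulo $3^i$. Then $\Gamma_\infty=\bigcap\Gamma_i$ fixes these vectors and is the corresponding lattice in dimension $n-2$. With $V=\mathbb H^{n-2}/\Gamma_\infty$, the quotient $\mathbb H^n/\Gamma_\infty$ is $V\times\mathbb R^2$ with the metric \eqref{hyptube}. Let $Z\subset\mathbb H^n$ be a compact set projecting onto $\{r\le\rho\}$. Only finitely many $\gamma\in\Gamma_1$ satisfy $\gamma Z\cap Z\ne\emptyset$, and for large $i$ those in $\Gamma_i$ belong to $\Gamma_\infty$. The tube then embeds in $\mathbb H^n/\Gamma_i$.
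\end{proof}

We shall replace the tube by the product of $V$ with a punctured torus.

\subsection*{The function $k$}
Let $a,a'\in\pi_1(V)$ represent closed geodesics with different images. Let $Y$ be a wedge of two circles $b,b'$, and let $F=\pi_1(Y)$. Given $R>0$, scale $V$ and $Y$ so that $a'$, $b$ and $b'$ all have length $R$. Let $\ell$ be the resulting length of $a$.

Choose $z_0=(x_0,y_0)\in V\times Y$, where $x_0$ lies on the geodesic $a'$ but not on $a$, and $y_0$ is the midpoint of $b'$. Let $\chi:V\times Y\to[0,1]$ be a smooth bump function with $\chi(z_0)=1$. Take its support so small that its projection to $Y$ lies in the interior of $b'$, and its projection to $V$ has $g_V$-distance $\rho_0>0$ from the geodesic $a$. Put
\[
k=1-\eta\chi,\qquad \eta=\min\{1/100,\ \tfrac18\tanh^2\rho_0\}.
\]
As a function on $V\times Y$, $k$ does not depend on $R$. So we can fix $\delta\in(0,1/100]$, independent of $R$, such that the closed geodesic of slope one through $z_0$ in the flat torus $a'\times b'$ satisfies
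\begin{equation}\label{gain}
\int k\,ds\le(\sqrt2-7\delta)R .
\end{equation}
Next fix $\varepsilon>0$ with $C_0\sqrt\varepsilon\le\delta^3/100$, where $C_0\ge1$ is the absolute constant of Lemma \ref{slope}. Three parameters remain: $T$ large, $w\le1$ small, and $R\ge100$ large. They will be chosen in this order in Section 4.

\subsection*{The surface $S$}
Take a flat cylinder of circumference $4R$ and height $w$, and attach its lower boundary to $Y$ along $bb'b^{-1}b'^{-1}$. The result is a punctured torus with geodesic boundary. It is flat except for one cone point, near which the metric is $ds^2+(2s)^2d\varphi^2$. Replace the function $2s$ by a smooth convex function on $[-w/4,\infty)$ that equals $s+w/4$ near $-w/4$ and equals $2s$ for $s\ge w/2$. This gives a smooth surface $S$ of nonpositive curvature with $\pi_1(S)=F$.

Collapsing $\{s\le0\}$ and then projecting the cylinder to its lower boundary defines a $1$-Lipschitz homotopy equivalence $S\to Y$. The surface $S$ consists of two flat strips of width $2w$ around the edges of $Y$, and of a vertex piece, which is a fixed surface scaled by $w$. The Friedrichs inequality on each piece gives
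\begin{equation}\label{trace}
\int_Su^2\le Cw\int_{\partial S}u^2+Cw^2\int_S|\nabla u|^2
\end{equation}
with an absolute constant $C$.

\subsection*{The metric}
Choose $Q_k(r)$ smooth in $(k,r)\in[0.99,1]\times\mathbb R$ and nondecreasing in $r$. We require it to be positive for $r>0$, independent of $k$ for $r\le w/2$, and to satisfy
\[
Q_k=0\ \text{ on }(-\infty,0],\qquad Q_k=k^2/m\ \text{ on }[w,T],\qquad Q_k=1\ \text{ on }[T+1,\infty).
\]
Let $f_k$ solve $f_k''=Q_kf_k$ with $f_k=1$ for $r\le0$. Give $V\times S$ the product metric, with $V$ scaled as above, and let $g_R$ be the induced metric on $\Sigma=V\times\partial S$. Pull $k$ back to $\Sigma$. Attach to $V\times S$ the end $\Sigma\times[0,\infty)$ with the metric
\begin{equation}\label{end}
dr^2+f(z,r)^2g_R,\qquad f(z,r)=f_{k(z)}(r).
\end{equation}
The resulting metric is smooth.

\begin{lemma}\label{closing}
Given $T$ and $w$, for all large $R$ the union of $V\times S$ and $\Sigma\times[0,R]$ embeds isometrically in a closed $n$-manifold of nonpositive curvature and rank $1$.
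\end{lemma}

\begin{proof}
For $r\le w/2$, \eqref{end} is a warped product with convex warping function and nonpositively curved fiber. So it has nonpositive curvature \cite{BO}. For $r\ge w/2$ the level sets are umbilic, with principal curvature $\sigma=\partial_rf/f\ge c$, and the radial sectional curvatures equal $-Q_k\le-c$. In fixed charts on $\Sigma$, the $z$-derivatives of $\log f$ and $\sigma$ are bounded uniformly in $r$. So the level sets have intrinsic curvature $O(R^{-2})$, and the mixed curvature terms, given by the Codazzi equation, are $O(R^{-1})$. By the Gauss equation, the curvature is negative on $\{r\ge w/2\}$ when $R$ is large.

Fix such an $R$. Both \eqref{end} and \eqref{hyptube} have the form $dr^2+e^{2r}\gamma_r$, where the metrics $\gamma_r$ on $\Sigma\cong V\times S^1$ converge exponentially fast, with all derivatives, as $r\to\infty$. On $[\rho,2\rho]$ pass from the first family to the second by a convex combination whose coefficients are fixed smooth functions of $r/\rho$. As $\rho\to\infty$, the shape operators of the level sets in this range tend to the identity, while their derivatives and the intrinsic curvatures tend to zero. The sectional curvature therefore tends to $-1$. Take $\rho\ge R$ large, and glue in the complement of $\{r\le2\rho\}$ in a manifold given by Lemma \ref{tube} for the radius $2\rho+1$. The result has points of negative curvature, so it has rank $1$.
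\end{proof}

From now on $M/\Gamma$ is this manifold. Since $V\times S$ has totally geodesic boundary, $\Gamma$ contains $\pi_1(V)\times F$, and $M$ contains $\mathcal C=\widetilde V\times\widetilde S$ as a closed convex subset. Let $\T=\widetilde Y$ be the Cayley tree of $F$, with edges of length $R$. Let
\[
\pi:M\to\widetilde V\times\T
\]
be the nearest point projection to $\mathcal C$, followed by the map induced by $S\to Y$. We view $k$ as a function on $M$ through $\pi$. We choose $p\in\mathcal C$ above the vertex $e$ of $\T$.

Let $r$ be the distance to $\mathcal C$. Along each normal ray from $\partial\mathcal C$, define $\bar f=f$ for $r\le T$, and continue $\bar f$ as a $C^1$ function that is affine for $r\ge T$. Put $\bar f=1$ on $\mathcal C$. Since $M$ has nonpositive curvature, Riccati comparison shows that the level sets of $r$ have principal curvatures at least $\partial_r\bar f/\bar f$. Consequently the local Lipschitz constant of $\pi$ is at most $1/\bar f$.

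\section{Estimates for the Green's function}

Let $\Lambda=\langle a\rangle\times F$ and $\Lambda'=\langle a'\rangle\times F$. Write $|g|$ for the word length in $F$, and set
\[
\|a^jg\|=(\ell^2j^2+R^2|g|^2)^{1/2},\qquad \|a'^jg\|=R(j^2+|g|^2)^{1/2},\qquad \theta^*=\sqrt{1-\theta^2}.
\]
For a bounded function $W\ge0$ let $G_W$ be the Green's function of $\Delta-W$. The next proposition contains all the information about the metric that is needed for parts (1) and (2) of Theorem \ref{main}.

\begin{proposition}\label{green}
The parameters $T,w,R$ can be chosen so that the following hold for $j,j'\in\mathbb Z$, $i\ge0$ and $g\in F$.
\begin{enumerate}
\item $ce^{-(1+\varepsilon)\|\gamma\|}\le\G(\gamma)\le Ce^{-0.98\|\gamma\|}$ for $\gamma\in\Lambda\cup\Lambda'$.
\item For $\theta\in[0.5,0.9]$,
\[
\G(a^jg)\le Ce^{-(1-\varepsilon)(\theta\ell|j|+\theta^*R|g|)},\qquad
\G(a'^jb^i)\le Ce^{-(1-\varepsilon)R(\theta|j|+\theta^*i)}.
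\]
\item $\G(a'^ib'^i)\ge ce^{-(\sqrt2-6\delta)Ri}$.
\item For every $\Theta>0$ there are smooth functions $W,W'\ge0$, positive at $p$, which are invariant under $\Lambda,\Lambda'$ respectively and have compact support modulo these groups, such that
\begin{gather*}
G_W(p,a^jgp),\ G_{W'}(p,a'^jgp)\le Ce^{-\Theta|j|-0.9R|g|},\\
G_{W+W'}(a^jp,a'^{j'}gp)\le Ce^{-\Theta|j|-\Theta|j'|-0.9R|g|},
\end{gather*}
whenever the two points are at distance at least $1$.
\end{enumerate}
With the same numbers $\ell$ and $R$, these statements hold for every smooth metric on $M/\Gamma$ that is sufficiently $C^2$ close to the given one.
\end{proposition}

In the proof we may decrease $\varepsilon$, so it is enough to obtain (1) and (2) with a fixed multiple of $\varepsilon$. The upper bounds come from a Hardy inequality.

\begin{lemma}\label{hardy}
If $T$ is large and $w$ is small, independently of $R$, then
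\[
\int_M|\nabla u|^2\ge(1-\varepsilon)\int_M\frac{k^2}{\bar f^2}\,u^2\qquad\text{for all }u\in C_c^\infty(M).
\]
\end{lemma}

\begin{proof}
Work on one normal ray. Let $\mathcal J$ be the Jacobian of the normal exponential map and $\sigma=\bar f'/\bar f$, so that $\mathcal J'/\mathcal J\ge m\sigma$. Let $\tau$ equal $(1-\varepsilon/2)m$ on $[0,T/2]$, equal $1$ on $[T,\infty)$, and be affine in between. Expanding $\int(u'+\tau\sigma u)^2\mathcal J\ge0$ and integrating by parts, with $\sigma(0)=0$, we get
\[
\int_0^\infty u'^2\mathcal J\,dr\ge\int_0^\infty Eu^2\mathcal J\,dr,\qquad E=\tau'\sigma+\tau\sigma'+\tau(m-\tau)\sigma^2 .
\]
On $[0,T]$ we have $f^2\sigma'=Q_kf^2-f'^2=\int_0^rQ_k'f^2\ge Q_k$. Hence $E\ge0$ on $[0,w]$, and $E\ge(1-\varepsilon/2)k^2/f^2$ on $[w,T/2]$. On $[T/2,T]$ we have $c\le\sigma\le1$, so $E\ge c\varepsilon-C/T\ge1/f^2$ for large $T$. On $[T,\infty)$ we have $\sigma'=-\sigma^2$, so $E=(m-2)f'(T)^2/\bar f^2\ge1/\bar f^2$. Thus
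\[
\int_0^\infty u'^2\mathcal J\,dr\ge(1-\varepsilon/2)\int_w^\infty\frac{k^2}{\bar f^2}u^2\mathcal J\,dr .
\]
It follows that $\sup_{[0,w]}u^2\le C\int_0^2u'^2+C\int_1^2u^2\le C\int_0^\infty u'^2\mathcal J$, where $C$ depends only on $n$. Integrate both inequalities over $\partial\mathcal C$. The second one and \eqref{trace} give $\int_{\{r\le w\}}u^2\le Cw\int_M|\nabla u|^2$, and the lemma follows for small $w$.
\end{proof}

\begin{lemma}\label{agmon}
Let $W\ge0$ be bounded, and let $\psi$ be a Lipschitz function on $M$ with
\begin{equation}\label{eikonal}
|\nabla\psi|^2\le(1-2\varepsilon)k^2/\bar f^2+W/2+\varepsilon\lambda_1/2 .
\end{equation}
Then $G_W(x,y)\le Ce^{\psi(x)-\psi(y)}$ for $d(x,y)\ge1$, with $C$ independent of $\psi$.
\end{lemma}

\begin{proof}
By Lemma \ref{hardy},
\begin{equation}\label{form}
\int|\nabla\psi|^2v^2\le(1-\varepsilon/2)\int(|\nabla v|^2+Wv^2)\qquad(v\in H^1(M)).
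\end{equation}
By truncation we may assume that $\psi$ is bounded. Let $\phi$ be the indicator function of the ball $B_x(1/4)$, let $u=G_W\phi$, and put $v=e^\psi u$. Testing $(W-\Delta)u=\phi$ against $e^{2\psi}u$ gives
\[
\int|\nabla v|^2+(W-|\nabla\psi|^2)v^2=\int e^\psi\phi\,v .
\]
Hence $\|e^\psi u\|_2\le2(\varepsilon\lambda_1)^{-1}\|e^\psi\phi\|_2$. Restrict the left side to $B_y(1/4)$ and apply the Harnack inequality in both variables.
\end{proof}

The lower bounds come from a Harnack inequality with almost the same exponent. Away from the vertices, we identify the edges of $\T$ with the center lines of the strips in $\widetilde S$.

\begin{lemma}\label{sharp}
If $T$ is large and $w$ is small, there are $r_1>r_0>0$ such that the following holds for all large $R$. Let $x,y\in\widetilde V\times\T$ with $d(x,y)=r_0$, and suppose that the $\T$-component of $x$ is at distance at least $2r_1$ from the vertices. Then every positive harmonic function $u$ on $B_x(r_1)$ satisfies
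\[
u(y)\ge e^{-(k(x)+4\varepsilon)r_0}u(x).
\]
\end{lemma}

\begin{proof}
For constant $k$, consider the model $\mathbb R^m\times\mathbb R$ with the metric $f^2dz^2+ds^2$, where $f=f_k(|s|-w)$. Let $\phi>0$ be the first Dirichlet eigenfunction of
\[
-(f^m\phi')'=\mu f^{m-2}\phi\qquad\text{on }(-T,T).
\]
As $w\to0$, $f$ tends to $\cosh(ks/\sqrt m)$ uniformly on $[-T,T]$. For this limiting function, $f^{-m}$ solves the equation on $\mathbb R$ with $\mu=k^2$ and decays exponentially. Inserting a cutoff of it in the Rayleigh quotient gives $\mu\le(k+\varepsilon)^2$ for large $T$ and small $w$.

Put $k_1=k+2\varepsilon$ and $\psi(z)=e^{-k_1|z|}-e^{-2k_1r_0}$. There is an $r_2$, independent of $r_0$, such that $\Delta_{\mathbb R^m}\psi\ge\mu\psi$ for $|z|\ge r_2$. Since $\Delta(\phi\psi)=f^{-2}\phi\,(\Delta_{\mathbb R^m}\psi-\mu\psi)$, the function $\phi\psi$ is subharmonic on $\{r_2\le|z|\le2r_0,\ |s|\le T\}$. It vanishes on the boundary of this region except where $|z|=r_2$. Let $u$ be positive and harmonic on a ball of large radius $r_1$ about the origin. The Harnack inequality on the inner boundary and the maximum principle give $u\ge cu(0,0)\phi\psi$ in the region, with $c$ independent of $r_0$. For large $r_0$ this implies $u(z,0)\ge e^{-(k+3\varepsilon)r_0}u(0,0)$ when $|z|=r_0$. All choices are uniform in $k\in[0.99,1]$.

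As $R\to\infty$, the balls $B_x(r_1)$ subconverge smoothly to balls in these models, and normalized positive harmonic functions subconverge with them. The lemma follows by contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{green}]
We begin with the lower bounds. By \eqref{harnack} we may assume $g\neq e$. In $\widetilde V\times\T$, the product of the axis of $a$ with $[e,g]$ is a flat strip. Take a straight segment in it that joins a point above $e$ to its image under $\gamma=a^jg$. Its length is $\|\gamma\|$. Apply Lemma \ref{sharp} to $G(p,\cdot)$ along this segment, in steps of length $r_0$. Apart from a bounded initial part, the portion not covered by these steps is a fraction $O(r_1/R)$ of the length. It lifts to a path in $\mathcal C$ of comparable length. There we use the gradient estimate, whose constant near $\mathcal C$ does not depend on $R$. For large $R$ we obtain
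\[
-\log\G(\gamma)\le\int k\,ds+5\varepsilon\|\gamma\|+C .
\]
The same argument applies to $a'$. This gives the lower bound in (1), and by \eqref{gain} it gives (3).

For the upper bounds we apply Lemma \ref{agmon} to $\psi=\psi_0\circ\pi$, for suitable $\psi_0$ on $\widetilde V\times\T$. For (1), take $0.98$ times the distance from $\pi(p)$.

Let $t:\widetilde V\to\mathbb R$ be the arclength coordinate of the projection to the axis of $a$. Then $|\nabla t|=1/\cosh\rho$, where $\rho$ is the $g_V$-distance to this axis. Define $t',\rho'$ in the same way for $a'$, and let $d_\T$ be the distance from $e$ in $\T$. For the first bound in (2), take $\psi_0=(1-2\varepsilon)(\pm\theta t+\theta^*d_\T)$. Condition \eqref{eikonal} holds because $1-\theta^2\tanh^2\rho\le k^2$, by the choice of $\eta$. For the second bound, replace $t$ by $t'$, and $d_\T$ by the coordinate of the projection of $\T$ to the axis of $b$. This coordinate is locally constant wherever $k\ne1$, and $\theta\le k$, so \eqref{eikonal} holds again.

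For (4), use the three functions
\[
\frac\Theta\ell|t|+0.9d_\T,\qquad \frac\Theta R|t'|+0.9d_\T,\qquad -\frac\Theta\ell|t|+\frac\Theta R|t'|+0.9d_\T .
\]
For the first one, the first term on the right of \eqref{eikonal} suffices where $\rho$ is large. The last term suffices where $r$ is large, since $\bar f\to\infty$. The remaining set is compact modulo $\Lambda$, and we take $W$ large on it. Choose $W'$ in the same way. If these sets and functions are large enough, the third function satisfies \eqref{eikonal} with $W+W'$. The two axes have no common endpoint, so $t$ is bounded on $\Lambda'p$ and $t'$ is bounded on $\Lambda p$. This gives (4).

Finally, perturb the metric slightly in $C^2$. Inequality \eqref{form} persists with $\varepsilon/4$ in place of $\varepsilon/2$, simultaneously for all the pairs $(\psi,W)$ above. Lemma \ref{sharp} persists, with $5\varepsilon$, by compactness of $M/\Gamma$. The gradient estimate also persists. So the proof applies to the new metric.
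\end{proof}

\section{Boundary Harnack inequalities}

By \eqref{harnack} we can fix $\Theta\ge1+\max(\ell,R)$ such that
\begin{equation}\label{Theta}
G_1(x,a^j\gamma p)\le Ce^{(\Theta-1)|j|}G_1(x,\gamma p)\qquad(x\in M,\ \gamma\in\Lambda).
\end{equation}
Let $W,W'$ be given by Proposition \ref{green}(4). From now on constants may depend on all these choices. Sections 5 and 6 are written for $(a,\ell,W)$. Unless stated otherwise, they apply equally to $(a^{-1},\ell,W)$ and to $(a',R,W')$. We shall often use that $\sum_{g\in F}e^{-0.05R|g|}<\infty$.

\subsection{Tilted Green's functions}
For $\theta\in[0.65,0.75]$ and $g\in F$ put
\[
\G_\theta(g)=\sum_{j\in\mathbb Z}e^{\theta\ell j}\G(a^jg).
\]
All estimates below are uniform in $\theta$. Proposition \ref{green}(1) gives
\begin{equation}\label{terms}
\begin{gathered}
e^{\theta\ell j}\G(a^jg)\le Ce^{-0.01\ell|j|-0.6R|g|},\\
\max_je^{\theta\ell j}\G(a^jg)\ge ce^{-(\theta^*+2\varepsilon)R|g|}\ge ce^{-0.8R|g|}.
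\end{gathered}
\end{equation}
For the second line, take $j$ nearest to $R|g|\theta/(\ell\theta^*)$. It follows that a maximizing $j$ satisfies $|j|\le C(1+|g|)$, and that the maximal term is at least $c\,\G_\theta(g)/(1+|g|)$. Using Proposition \ref{green}(2) with $\theta+2\varepsilon$ we also get
\begin{equation}\label{rate}
ce^{-(\theta^*+4\varepsilon)R|g|}\le\G_\theta(g)\le Ce^{-(\theta^*-4\varepsilon)R|g|}.
\end{equation}
For $a'$, the upper bound in \eqref{rate} is claimed only when $g=b^i$.

Let $A=\{W>0\}$, and let $D\ni p$ be a bounded Borel fundamental domain for $\Lambda$ in $A$. The kernel
\[
P(x,dy)=G_W(x,y)W(y)\,dy
\]
defines a $\Lambda$-invariant sub-Markov chain. It records the position of Brownian motion at the rings of a clock that runs at rate $W$. Every positive harmonic $u$ satisfies $Pu\le u$, and $\sum_{N\ge1}P^N(x,dy)=G(x,y)W(y)\,dy$. Hence
\[
u_\gamma:=\sum_{N\ge0}P^N1_{\gamma D}\asymp G_1(\cdot,\gamma p)\qquad(\gamma\in\Lambda),
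\]
and $u_\gamma$ is harmonic off $\gamma\overline D$. By Proposition \ref{green}(4), the Harnack inequality and the local integrability of $G_W$,
\begin{equation}\label{jump}
P(x,a^jgD)\le Ce^{-\Theta|j|-0.9R|g|}\qquad(x\in D).
\end{equation}
The gap between the rate $0.9R$ here and the rate $0.8R$ in \eqref{terms} takes the place of negative curvature.

Call $u$ \emph{regular} if it is a positive harmonic function or a convergent positive combination of the $u_\gamma$. A regular function satisfies $Pu\le u$, and $u\asymp u(\gamma p)$ on $\gamma D$, with uniform constants. Call $u$ \emph{$\theta$-automorphic} if $u\circ a=e^{\theta\ell}u$. The function
\[
v_g=\sum_je^{\theta\ell j}u_{a^jg}
\]
has both properties, and $v_g(g'p)\asymp\G_\theta(g'^{-1}g)$.

For $E\subset A$ let $H_E(x,\cdot)$ be the distribution of the first position in $E$, time $0$ included, of the chain started at $x$. Then $H_Eu\le u$ for regular $u$, and $H_Eu_\gamma=u_\gamma$ if $\gamma D\subset E$. Comparing the two sides first on $E=\gamma D$, respectively on $E=\langle a\rangle gD$, and then applying $H_E$, we find
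\begin{align}
u&\ge cu(\gamma p)u_\gamma&&\text{for regular }u,\label{dom}\\
u&\ge cu(gp)v_g&&\text{for regular $\theta$-automorphic }u.\label{dom2}
\end{align}
In particular $\G(\gamma\gamma')\ge c\G(\gamma)\G(\gamma')$. By \eqref{terms}, a regular $\theta$-automorphic $u$ also satisfies
\begin{equation}\label{slow}
u(g'p)\le Ce^{0.8R|g^{-1}g'|}u(gp).
\end{equation}

For $g\ne e$ let $F_g$ be the set of reduced words that begin with $g$. Put $A_g=\langle a\rangle F_gD$ and $H_g=H_{A_g}$.

\begin{lemma}\label{entrance}
Suppose that $|\phi|\le\beta(g')e^{\theta\ell j}$ on $a^jg'D$, for all $j$ and all $g'\in F_g$. Then
\[
H_g|\phi|\le Cv_g\sum_{g'\in F_g}e^{-0.9R|g^{-1}g'|}\beta(g')\qquad\text{on }A\setminus A_g .
\]
\end{lemma}

\begin{proof}
Denote the sum by $B$. If $g''\notin F_g$, every geodesic from $g''$ to $F_g$ passes through $g$. So \eqref{jump} gives $P(1_{A_g}|\phi|)\le CBe^{\theta\ell i-0.9R|g^{-1}g''|}$ on $a^ig''D$. Decomposing according to the last position before the chain enters $A_g$, we obtain
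\[
H_g|\phi|\le CB\sum_{g''\notin F_g}e^{-0.9R|g^{-1}g''|}v_{g''}\qquad\text{on }A\setminus A_g.
\]
By \eqref{dom2} and \eqref{terms}, $v_{g''}\le Ce^{0.8R|g^{-1}g''|}v_g$. The lemma follows.
\end{proof}

\begin{theorem}\label{bhi}
If $u$ is regular and $\theta$-automorphic and $H_gu=u$, then $u\asymp u(gp)v_g$ on $A\setminus A_g$. In particular,
\[
\G_\theta(gg')\asymp\G_\theta(g)\G_\theta(g')\qquad\text{whenever }|gg'|=|g|+|g'|.
\]
\end{theorem}

\begin{proof}
The lower bound is \eqref{dom2}. The upper bound follows from Lemma \ref{entrance} and \eqref{slow}. For the last statement take $u=v_{gg'}$ and evaluate at $p$.
\end{proof}

\subsection{Minimal harmonic functions}
Let $J=[0.67,0.73]$, and let $\partial F$ be the space of infinite reduced words.

\begin{definition}
A positive harmonic function $u$ \emph{has pole} $\xi\in\partial F$ if $H_gu(p)=u(p)$ for every prefix $g\ne e$ of $\xi$.
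\end{definition}

In that case $Pu=u$ and $H_gu=u$ on all of $M$. Indeed, off $A_g$ we have $u-H_gu=(u-Pu)+P(u-H_gu)$, and both terms are nonnegative. The first solves $(\Delta-W)v=0$ and vanishes at $p$, so it vanishes identically. The second vanishes at $p$, so $u=H_gu$ almost everywhere on $A$, and then it too vanishes identically. Note also that the condition for one prefix implies it for all shorter ones.

\begin{lemma}\label{limit}
Let $u_\nu$ be regular functions that converge pointwise to a positive harmonic function $u$. Assume that, for each prefix $g\neq e$ of $\xi$, we have $H_gu_\nu=u_\nu$ for large $\nu$. Assume also that for some $\theta\in J$ and all large $\nu$,
\begin{equation}\label{growth}
u_\nu(a^jg'p)\le Ce^{\theta\ell j+0.01\ell|j|+0.85R|g'|}\qquad(j\in\mathbb Z,\ g'\in F).
\end{equation}
Then $u$ has pole $\xi$.
\end{lemma}

\begin{proof}
Lemma \ref{entrance}, used with $\theta\pm0.02$, gives
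\[
H_g(p,a^jg'D)\le C(g)e^{-\theta\ell j-0.02\ell|j|-0.9R|g'|}.
\]
So $H_gu_\nu(p)\to H_gu(p)$ by dominated convergence.
\end{proof}

\begin{proposition}\label{kernel}
For $(\theta,\xi)\in J\times\partial F$ there is a unique positive harmonic function $K_{\theta,\xi}$ that has pole $\xi$ and satisfies $K_{\theta,\xi}(a^jp)=e^{\theta\ell j}$ for all $j$. It is minimal and $\theta$-automorphic, and it depends continuously on $(\theta,\xi)$. For $g\in F$, $K_{\theta,g\xi}$ is proportional to $K_{\theta,\xi}\circ g^{-1}$. If $g_0$ is the longest common prefix of $g$ and $\xi$, then
\begin{equation}\label{size}
K_{\theta,\xi}(gp)\asymp\G_\theta(g^{-1}g_0)/\G_\theta(g_0).
\end{equation}
\end{proposition}

\begin{proof}
Let $g$ run through the prefixes of $\xi$. A subsequence of $v_g/v_g(p)$ converges to a $\theta$-automorphic harmonic function $K$ with $K(p)=1$. By \eqref{slow} and Lemma \ref{limit}, $K$ has pole $\xi$.

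Let $u$ be any $\theta$-automorphic positive harmonic function with pole $\xi$. By Theorem \ref{bhi}, both $u/u(p)$ and $K$ are comparable to $v_g/v_g(p)$ on $A\setminus A_g$, uniformly in the prefix $g$. Hence $u\asymp u(p)K$ on $A$, and on $M$ after applying $P$. Let $c_*$ be the largest constant with $u\ge c_*K$. If $u-c_*K$ were not zero, the same comparison would apply to it and contradict the choice of $c_*$. So $u$ is a multiple of $K$.

Now assume only that $u$ has pole $\xi$ and that $u(a^jp)=e^{\theta\ell j}$. Write $u=\int h\,d\alpha(h)$ with $h$ minimal. Since $H_gh\le h$, almost every $h$ has pole $\xi$. For such $h$ we use the argument of Choquet and Deny \cite{CD}. The element $a$ is central in $\Lambda$, so it has bounded displacement on $A$, and $h\circ a\le Ch$ there. Therefore $h\circ a=P(h\circ a)\le Ch$ on $M$, and minimality gives $h\circ a=h(ap)h$. The random variable $h(ap)$ thus has mean $e^{\theta\ell}$ and second moment $e^{2\theta\ell}$, so it is constant. Hence $h=K$ almost surely. This proves uniqueness and, taking $u=K$, minimality.

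Continuity follows from uniqueness, \eqref{slow} and Lemma \ref{limit}. Equivariance follows from uniqueness, since $gA_{g'}=A_{gg'}$ for long prefixes $g'$ of $\xi$. To get \eqref{size}, apply Theorem \ref{bhi} with the prefix of length $|g_0|+1$, at the points $p$ and $gp$.
\end{proof}

The kernel is insensitive to distant letters of $\xi$, in the following uniform sense.

\begin{lemma}\label{memory}
Given $\theta\in J$ and $\beta>0$, there is an $N$ with the following property. If $g\neq e$ is a prefix of $\xi$, and $\xi'$ has the same first $|g|+N$ letters as $\xi$, then $|K_{\theta,\xi'}-K_{\theta,\xi}|\le\beta K_{\theta,\xi}$ on $A\setminus A_g$.
\end{lemma}

\begin{proof}
Omit $\theta$ from the notation, and put
\[
\phi=\frac{K_{\xi'}}{K_{\xi'}(gp)}-\frac{K_\xi}{K_\xi(gp)}=(K_{g^{-1}\xi'}-K_{g^{-1}\xi})\circ g^{-1}.
\]
Then $H_g\phi=\phi$. The words $g^{-1}\xi$ and $g^{-1}\xi'$ share $N$ letters. By uniform continuity on $\partial F$ and by \eqref{slow}, the sum in Lemma \ref{entrance} for $\phi$ tends to $0$ as $N\to\infty$, uniformly in $g,\xi,\xi'$. With \eqref{dom2} this gives $|\phi|\le o(1)K_\xi/K_\xi(gp)$ on $A\setminus A_g$. So $K_{\xi'}/K_\xi$ is constant on this set up to a factor $1+o(1)$. It equals $1$ at $p$, which proves the lemma.
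\end{proof}

\section{A ratio limit theorem}

\begin{definition}
Let $\theta\in J$. A sequence $\gamma_\nu=a^{j_\nu}g_\nu$ with $|g_\nu|\to\infty$ is \emph{$\theta$-typical} if
\[
e^{\theta\ell j_\nu}\G(\gamma_\nu)\ge e^{-o(|g_\nu|)}\G_\theta(g_\nu).
\]
\end{definition}

For example, this holds if $j_\nu$ gives the maximal term of $\G_\theta(g_\nu)$. By \eqref{harnack}, a typical sequence remains typical when it is multiplied, on either side, by elements of $\Lambda$ of word length $o(|g_\nu|)$.

\begin{theorem}\label{ratio}
If $\gamma_\nu=a^{j_\nu}g_\nu$ is $\theta$-typical and $g_\nu\to\xi\in\partial F$, then $h_{\gamma_\nu p}\to K_{\theta,\xi}$.
\end{theorem}

\begin{proof}
We first show that every $\theta$-typical sequence satisfies
\begin{equation}\label{onestep}
u_{a^{-1}\gamma_\nu}(p)/u_{\gamma_\nu}(p)\to e^{\theta\ell}.
\end{equation}
Let $c_0>0$ be a lower bound for $G_W$ on $D\times(D\cup aD)$. For $x\in\gamma D$ put $P_1(x,dy)=c_01_{\gamma D}(y)W(y)\,dy$, and let $\mathbf a\phi=\phi\circ a$. On $A$ we have $P=P_0+P_1(1+\mathbf a)$, where $P_0\ge0$ and $\mathbf a$ commutes with $P_0$ and $P_1$. Call a step of the chain \emph{marked} if it uses the second summand.

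Fix $g\in F$. Let $\Omega(l,i)$ be the total mass sent from $p$ to $a^igD$ by all products of $P_0$ and $P_1$ in which $P_1$ occurs exactly $l$ times. Then
\begin{equation}\label{binomial}
u_{a^jg}(p)=\sum_{l\ge s\ge0}\binom ls\Omega(l,j-s),
\end{equation}
and $l$ is the number of marked steps. Give the triple $(l,s,i)$ the mass $\binom lse^{\theta\ell(i+s)}\Omega(l,i)$. The total mass is $v_g(p)\asymp\G_\theta(g)$. Given $(l,i)$, the variable $s$ is binomial with success probability $\kappa=e^{\theta\ell}/(1+e^{\theta\ell})$.

We claim that, for small $c_1>0$, the triples with $l\le c_1|g|$ have mass at most $Ce^{-c|g|}\G_\theta(g)$. Let $K=K_{\theta,\xi'}$, where $\xi'$ begins with $g$, and consider the Markov chain with kernel $P(x,dy)K(y)/K(x)$. At each step, whatever the past, a mark occurs with probability at least $c$. By \eqref{jump} and \eqref{slow}, the length $X$ of the jump in $F$ satisfies $\mathbb Ee^X\le C$, again whatever the past. By \eqref{size}, $K\asymp e^{\theta\ell j}/\G_\theta(g)$ on $a^jgD$. So the mass in question is comparable to $\G_\theta(g)$ times
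\[
\sum_N\mathbb P\big(\text{at time $N$ the chain is in $\langle a\rangle gD$ and has at most $c_1|g|$ marks}\big).
\]
Each term is at most $C^Ne^{-|g|}$, which handles $N\le c_2|g|$ for small $c_2$. For $N>c_2|g|$ each term is at most $e^{-cN}$, provided $c_1$ is small compared with $c_2$. This proves the claim.

Fix a small $\beta>0$. By Hoeffding's inequality, the triples with $l>c_1|g|$ and $|s/l-\kappa|>\beta$ also form a fraction of the mass that is exponentially small in $|g|$. Both $\gamma_\nu$ and $a^{-1}\gamma_\nu$ are typical. So in \eqref{binomial}, for either of them, all but a fraction $o(1)$ of the sum comes from terms with $l>c_1|g_\nu|$ and $|s/l-\kappa|\le\beta$. Match the term $(l,s)$ for $\gamma_\nu$ with the term $(l,s-1)$ for $a^{-1}\gamma_\nu$. The ratio of the second to the first is $s/(l-s+1)=e^{\theta\ell}+O(\beta)+o(1)$. Letting $\beta\to0$ gives \eqref{onestep}.

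Put $\hat u_\nu=u_{\gamma_\nu}/u_{\gamma_\nu}(p)$. We check \eqref{growth} for these functions. Statement \eqref{onestep} applies to $\sigma_\nu^{-1}\gamma_\nu$ whenever $\sigma_\nu\in\Lambda$ has length $o(|g_\nu|)$. Arguing by contradiction, for each $\beta>0$ we find $\beta'>0$ such that, for large $\nu$,
\[
\big|\log\big(\hat u_\nu(a\sigma p)/\hat u_\nu(\sigma p)\big)-\theta\ell\big|\le\beta\qquad\text{for all $\sigma\in\Lambda$ of length at most }\beta'|g_\nu|.
\]
Given $g$, let $i$ give the maximal term of $\G_\theta(g)$, so that $|i|\le C(1+|g|)$. By \eqref{dom} at $p$ and by \eqref{terms}, $\hat u_\nu(a^igp)\le Ce^{\theta\ell i+0.8R|g|}$. If $|j|+|g|\le c\beta'|g_\nu|$, moving from $i$ to $j$ gives
\[
\hat u_\nu(a^jgp)\le Ce^{\theta\ell j+0.8R|g|+\beta|j-i|}.
\]
For small $\beta$ this implies \eqref{growth}. For the other pairs $(j,g)$, use $u_{\gamma_\nu}\le e^{-\theta\ell j_\nu}v_{g_\nu}$. Typicality and \eqref{slow} then give $\hat u_\nu(a^jgp)\le Ce^{\theta\ell j+0.8R|g|+o(|g_\nu|)}$, and \eqref{growth} follows again.

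By Lemma \ref{limit}, every limit $u$ of the $\hat u_\nu$ has pole $\xi$. By \eqref{onestep}, $u(a^jp)=e^{\theta\ell j}$. Hence $\hat u_\nu\to K_{\theta,\xi}$. Every limit of $h_{\gamma_\nu p}$ is comparable to this minimal function, and therefore equal to it.
\end{proof}

For a large integer $L$ put $\lambda=L\ell/R$. We call the set of words $g$ with $(1-\delta)\lambda\le|g|\le(1+\delta)\lambda$ the \emph{zone}. The next two lemmas concern $a^{\pm1}$ only.

\begin{lemma}\label{slope}
There is an absolute constant $C_0$ such that every $\theta$-typical sequence satisfies
\begin{equation}\label{direction}
\limsup_\nu\Big|\frac{\ell j_\nu}{R|g_\nu|}-\frac\theta{\theta^*}\Big|\le C_0\sqrt\varepsilon .
\end{equation}
If $L\to\infty$ and $g_L$ lies in the zone, then a subsequence of $a^Lg_L$ is $\theta$-typical for some $\theta\in J$.
\end{lemma}

\begin{proof}
Let $\tilde\theta=\theta\pm\sqrt\varepsilon$. By typicality and \eqref{rate},
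\[
e^{(\tilde\theta-\theta)\ell j_\nu}\le e^{o(|g_\nu|)}\G_{\tilde\theta}(g_\nu)/\G_\theta(g_\nu)\le e^{(\theta^*-\tilde\theta^*+8\varepsilon+o(1))R|g_\nu|}.
\]
Since $\theta^*-\tilde\theta^*=\pm\sqrt\varepsilon\,\theta/\theta^*+O(\varepsilon)$, this gives \eqref{direction}.

Cut $g_L$ into $O(\sqrt L)$ consecutive subwords $g^{(i)}$ of lengths between $\sqrt L$ and $3\sqrt L$. Consider the convex piecewise affine function
\[
\theta\longmapsto\sum_i\max_j\big(\theta\ell j+\log\G(a^jg^{(i)})\big)-\theta\ell L\qquad(\theta\in J).
\]
Its one-sided derivatives have the form $\ell(\sum_ij_i-L)$, where the $j_i$ are maximizers. Maximizers form typical sequences, so \eqref{direction} applies to them. We have $\theta/\theta^*<0.91$ at the left end of $J$ and $\theta/\theta^*>1.06$ at the right end. So for large $L$ the function has an interior minimum $\theta_L$. At $\theta_L$, the number $L$ lies between the sum of the smallest maximizers and the sum of the largest ones. Changing one maximizer at a time, we can arrange that $|\sum_ij_i-L|\le C\sqrt L$. By \eqref{harnack}, \eqref{dom} and Theorem \ref{bhi},
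\begin{align*}
e^{\theta_L\ell L}\G(a^Lg_L)&\ge e^{-C\sqrt L}\prod_ie^{\theta_L\ell j_i}\G(a^{j_i}g^{(i)})\\
&\ge e^{-o(L)}\prod_i\G_{\theta_L}(g^{(i)})\ge e^{-o(L)}\G_{\theta_L}(g_L).
\end{align*}
Pass to a subsequence with $\theta_L\to\theta$. The function $\log\G_\theta(g_L)$ is convex in $\theta$ and is $O(L)$ on $[0.65,0.75]$, so it is $CL$-Lipschitz on $J$. We may therefore replace $\theta_L$ by $\theta$.
\end{proof}

\begin{lemma}\label{decay}
For large $L$, if $g$ and $gg'$ lie in the zone and $|gg'|=|g|+|g'|$, then
\[
ce^{-(1/\sqrt2+\delta)R|g'|}\le\frac{\G(a^Lgg')}{\G(a^Lg)}\le Ce^{-(1/\sqrt2-\delta)R|g'|}.
\]
\end{lemma}

\begin{proof}
By the symmetry of $G$, the ratio equals $h_{a^{-L}g^{-1}p}(g'p)$. Fix $g'$ and let $L\to\infty$, with $g=g_L$. Apply Lemma \ref{slope} and Theorem \ref{ratio} to $a^{-1}$. Along a subsequence the ratio tends to $K_{\theta,\xi}(g'p)$, where the kernel is the one for $a^{-1}$, and $\xi=\lim g_L^{-1}$ has no nontrivial common prefix with $g'$. By \eqref{direction}, $|\theta^*-1/\sqrt2|\le\delta/2$. By \eqref{size} and \eqref{rate}, the logarithm of the limit differs from $-R|g'|/\sqrt2$ by at most $\frac34\delta R|g'|+C$. So for one sufficiently large length $|g'|$, and all large $L$, the stated bounds hold with $c=C=1$. The general case follows by cutting $g'$ into pieces of that length and using \eqref{harnack} for the remainder.
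\end{proof}

\section{Proof of Theorem \ref{main}}

Put
\[
I=\Big[\frac1{\sqrt2}-\frac{\delta^3}{10},\ \frac1{\sqrt2}+\frac{\delta^3}{10}\Big],\qquad K_\theta=K_{\theta,b^\infty}\quad(\theta\in I),
\]
where the kernels are those of $a$. For $a'$ we use only the parameter $\theta'=1/\sqrt2-3\delta\in J$. We write $P'$, $D'$, $\G'$ and $K'_\xi$ for the corresponding chain, fundamental domain, tilted Green's function and kernels. Since $(\theta')^*\ge1/\sqrt2+2.5\delta$, \eqref{rate} and Proposition \ref{green}(3) give
\begin{equation}\label{letters}
\G'(b^i)\le Ce^{-(1/\sqrt2+2\delta)Ri},\qquad \G'(b'^i)\ge ce^{-(1/\sqrt2-3\delta)Ri}.
\end{equation}
The rates in Lemma \ref{decay} lie strictly between these two. This is the purpose of the bump in $k$.

We shall approximate every mixture of the $K_\theta$ by translates of $K'_{b'^\infty}$. The first step is to decompose such a translate according to the word $s$ at which the path turns from $a$ to $a'$.

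\begin{lemma}\label{transfer}
Let $\phi$ be a linear combination of kernels $K'_\xi$, and put $\|\phi\|_s=\sup_{sD'}|\phi|$. For each $x\in M$ and all $L\ge L(x)$,
\[
|\phi(a^{-L}x)|\le C\sum_{s\in F}G_1(x,a^Lsp)\sum_{s'\in F}e^{-0.9R|s^{-1}s'|}\|\phi\|_{s'} .
\]
Here $C$ is independent of $x$, $L$ and $\phi$, and $L(x)$ is independent of $\phi$. Moreover,
\[
K'_\xi(a^{-L}p)\ge c\sum_{s\in F}\G(a^Ls)K'_\xi(sp).
\]
\end{lemma}

\begin{proof}
Let $B(s)$ be the inner sum, and put $\Psi(y)=\int G_{W+W'}(y,y')W'(y')|\phi(y')|\,dy'$. Since $\phi\circ a'=e^{\theta'R}\phi$, Proposition \ref{green}(4) gives $\Psi\le Ce^{-\Theta|i|}B(s)$ on $a^isD$. In the same way, $\Psi(a^{-L}x)\le C(x)e^{-\Theta L}B(e)$. We have $\phi=P'\phi$, and the resolvent identity gives $G_{W'}\le G_{W+W'}+GWG_{W+W'}$ as positive operators. Hence
\[
|\phi(a^{-L}x)|\le\Psi(a^{-L}x)+C\sum_{i,s}G_1(x,a^{L+i}sp)e^{-\Theta|i|}B(s).
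\]
By \eqref{Theta}, the sum over $i$ is at most $CG_1(x,a^Lsp)B(s)$. Also by \eqref{Theta}, the first term is at most $C(x)e^{-L}G_1(x,a^Lp)B(e)$. This proves the first inequality.

For the second, let $u=\sum_{s\in F}K'_\xi(sp)u_s$ and $E=FD$. By \eqref{slow} for $a'$, and the bound $\G(s)\le Ce^{-0.98R|s|}$, we have $u\le CK'_\xi$ on $E$. Therefore $u=H_Eu\le CK'_\xi$ on $M$. Evaluate this at $a^{-L}p$.
\end{proof}

Let $q_0=\lceil(1-\delta^3)\lambda\rceil$. Call $g\in F$ \emph{admissible} if it is a positive word in $b,b'$ that begins with $b^{q_0}$ and has length at most $(1+\delta^3)\lambda$. Let $E(g)$ be the set of its admissible prefixes, which is a segment in the tree. For $s\in F$ and admissible $g$ define
\begin{gather*}
\mu(s)=\frac{\G(a^Ls)}{Z_L\G'(s)},\qquad \Phi_g=\frac{K'_{gb'^\infty}}{Z_L},\\
U_g(x)=\Phi_g(a^{-L}x),\qquad \omega_g(s)=\G(a^Ls)\Phi_g(sp),
\end{gather*}
where $Z_L$ is chosen so that $\mu(b^{q_0})=L^{-2}$. The harmonic function $U_g$ is a multiple of $K'_{b'^\infty}\circ(a^Lg)^{-1}$. By \eqref{size}, $\omega_g(s)\asymp\mu(s)$ for the prefixes $s$ of $gb'^\infty$. So Lemma \ref{transfer} gives
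\begin{equation}\label{accumulate}
U_g(p)\ge c\sum_{s\in E(g)}\mu(s).
\end{equation}

By Lemma \ref{decay}, Theorem \ref{bhi} and \eqref{letters}, positive words satisfy
\begin{equation}\label{updown}
\mu(sb^i)\ge ce^{\delta Ri}\mu(s),\qquad \mu(sb'^i)\le Ce^{-\delta Ri}\mu(s),
\end{equation}
as long as they lie in the zone. Adding one letter changes $\mu$ by a bounded factor. We can therefore fix $N$, independent of $L$, such that for positive words in the zone
\begin{equation}\label{steer}
2\le\frac{\mu(sb^N)}{\mu(s)}\le C,\qquad c\le\frac{\mu(sb'^N)}{\mu(s)}\le\frac12 .
\end{equation}

Next we show that the weights $\omega_g$ are concentrated near $E(g)$.

\begin{lemma}\label{weights}
Let $L$ be large and $g$ admissible. Let $\bar s$ denote the point of $E(g)$ nearest to $s$. After discarding a set of words whose total $\omega_g$-weight is at most $Ce^{-cL}$, we have
\[
\sum_{\bar s=s_0,\ |s_0^{-1}s|\ge l}\omega_g(s)\le Ce^{-cl}\mu(s_0)\qquad(s_0\in E(g),\ l\ge0).
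\]
\end{lemma}

\begin{proof}
Let $\xi_q$ be the prefix of length $q$ of $\xi=gb'^\infty$. Given $s$, let $\xi_q$ be its longest common prefix with $\xi$, and put $i=|s|-q$. There are at most $4\cdot3^i$ words with given $(q,i)$. By \eqref{size}, $\Phi_g(sp)\le C\Phi_g(\xi_qp)$.

Proposition \ref{green}(2) with $\theta=1/\sqrt2$, and the lower bound in Proposition \ref{green}(1), give
\[
\frac{\G(a^Ls)}{\G(a^L\xi_{q_0})}\le C\exp\Big(-\frac{(1-\varepsilon)R(q+i-q_0)}{\sqrt2}+\delta^3R\lambda\Big).
\]
Here we used $(\lambda^2+q_0^2)^{1/2}\le(\lambda+q_0)/\sqrt2+\delta^6\lambda$. Apply \eqref{size}, Theorem \ref{bhi} and \eqref{letters} to the initial part $b^{q_0}$ and the tail $b'^\infty$ of $\xi$. Apply \eqref{slow} to the at most $2\delta^3\lambda$ letters in between. This gives
\[
\frac{\Phi_g(\xi_qp)}{\Phi_g(\xi_{q_0}p)}\le C\exp\Big(\frac{R(q-q_0)}{\sqrt2}-2\delta R|q-q_0|+\delta^3R\lambda\Big).
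\]
Multiplying, we get $\omega_g(s)\le C\exp(-\delta R|q-q_0|-Ri/2+2\delta^3R\lambda)$. Since $\delta\le1/100$, the words with $|q-q_0|+i\ge\delta\lambda/2$ have total weight at most $Ce^{-cL}$. We discard them.

For the other words, $s$ and $\xi_q$ lie in the zone. Lemma \ref{decay} and \eqref{updown} give
\[
\omega_g(s)\le Ce^{-Ri/2}\mu(\xi_q)\le Ce^{-Ri/2-\delta R\,|q-|\bar s||}\mu(\bar s).
\]
Since $|\bar s^{-1}s|=i+\big|q-|\bar s|\big|$, the lemma follows by summation.
\end{proof}

\begin{lemma}\label{increment}
Let $g$ be a prefix of $\tilde g$, both admissible and depending on $L$. Suppose that $\max_{E(\tilde g)}\mu=O(L^{-1/2})$ and $\sum_{E(\tilde g)}\mu=O(1)$. Then for each $x\in M$, as $L\to\infty$,
\[
|U_{\tilde g}(x)-U_g(x)|\le C\sum_{s_0\in E(\tilde g)\setminus E(g)}\mu(s_0)\max_{|s_0^{-1}s|\le L^{1/4}}h_{a^Lsp}(x)+o(1),
\]
with $C$ independent of $x$. Also $U_{b^{q_0}}(x)\to0$.
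\end{lemma}

\begin{proof}
For large $L$ and all $s$ we have $G_1(x,a^Lsp)=\G(a^Ls)h_{a^Lsp}(x)$, and $h_{a^Lsp}(x)\le C(x)$ by \eqref{harnack}. Lemma \ref{transfer} and \eqref{slow} give $U_g(x)\le C(x)\sum_s\omega_g(s)$. For $g=b^{q_0}$ this is $O(L^{-2})$, by Lemma \ref{weights}.

Now apply Lemma \ref{transfer} to $\phi=\Phi_{\tilde g}-\Phi_g$, and let $B(s)$ be the inner sum. Call $s$ \emph{old} if its common prefix with $g$ has length at most $|g|-L^{1/4}$. Let $s$ be old. If $|s^{-1}s'|\le L^{1/4}/2$, Lemma \ref{memory} gives $\|\phi\|_{s'}=o(1)\Phi_g(s'p)$, uniformly in $s$ and $s'$. In particular $\Phi_{\tilde g}(sp)\le2\Phi_g(sp)$. So by \eqref{slow} we have $\|\phi\|_{s'}\le Ce^{0.8R|s^{-1}s'|}\Phi_g(sp)$ for all $s'$, with $o(1)$ in place of $C$ when $|s^{-1}s'|\le L^{1/4}/2$. Hence $B(s)=o(1)\Phi_g(sp)$. The old words therefore contribute $o(1)\sum_s\omega_g(s)=o(1)$.

For the other words we use $B(s)\le C(\Phi_g+\Phi_{\tilde g})(sp)$. Their contribution is at most
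\[
C\sum_{s\text{ not old}}\big(\omega_g(s)+\omega_{\tilde g}(s)\big)h_{a^Lsp}(x).
\]
Apply Lemma \ref{weights} to $g$ and to $\tilde g$. In both cases a word that is not old has $|\bar s|>|g|-L^{1/4}$. So those with $\bar s\in E(g)$ have total weight $O(L^{1/4}L^{-1/2})$. The discarded words, and those with $|\bar s^{-1}s|>L^{1/4}$, have total weight $o(1)$. What remains is bounded by the sum in the statement.
\end{proof}

\subsection*{Construction of the words}
For $g$ in the zone put
\[
\vartheta(g)=\ell^{-1}\log h_{a^Lgp}(ap).
\]
If $a^Lg_L$ is $\theta$-typical, then $\vartheta(g_L)\to\theta$ by Theorem \ref{ratio}. By Lemma \ref{slope}, every sequence in the zone has a typical subsequence. This has two consequences.
\begin{enumerate}
\item[(i)] Suppose that $g_L$ is admissible, $\vartheta(g_L)\to\theta\in I$, and $|g_L^{-1}s_L|=o(L)$. Then $h_{a^Ls_Lp}\to K_\theta$, because $s_L\to b^\infty$. Without the assumption on $\vartheta(g_L)$, we still have $\vartheta(s_L)-\vartheta(g_L)\to0$.
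\item[(ii)] For large $L$ we have $\vartheta(b^{q_0})>\max I$, and $\vartheta(g)<\min I$ for every admissible $g$ with $|g|\ge(1+\delta^3/2)\lambda$. This follows from \eqref{direction} and the choice of $\varepsilon$.
\end{enumerate}

Fix $\theta_1>\dots>\theta_l$ in $I$ and positive numbers $t_1,\dots,t_l$ with sum $1$. For each large $L$ we build a word, starting from $g_0=b^{q_0}$. A \emph{step at level $\tau$} appends $b^N$ to the current word $g$ if $\mu(g)<\tau$, and appends $b'^N$ otherwise. For $i=1,\dots,l$ we carry out two phases.
\begin{itemize}
\item \emph{Waiting.} Make steps at level $L^{-2}$ until $\vartheta(g)\le\theta_i$. Call the resulting word $\hat g_i$.
\item \emph{Filling.} Make steps at level $L^{-1/2}$ until $U_g(p)\ge t_1+\dots+t_i$. Call the resulting word $g_i$.
\end{itemize}

We check that the procedure ends. As long as the words are admissible, \eqref{steer} shows that $cL^{-2}\le\mu\le CL^{-1/2}$. In a phase at level $\tau$, the value of $\mu$ moves geometrically toward $\tau$, and after $O(\log L)$ steps it stays comparable to $\tau$. So the prefixes created in a waiting phase have total $\mu$-weight $O(L^{-1/2})$. By \eqref{accumulate}, a filling phase has $O(\sqrt L)$ steps, and hence total weight $O(1)$. By (ii), no waiting step is made once $|g|\ge(1+\delta^3/2)\lambda$. All words therefore have length at most $(1+\delta^3/2)\lambda+O(\sqrt L)$. So they remain admissible, the procedure ends, and Lemma \ref{increment} applies to any two of them.

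We claim that $\vartheta(\hat g_i)\to\theta_i$. The $i$-th waiting phase starts with $\vartheta>\theta_i$. For $i=1$ this is (ii). For $i>1$ it follows by induction from (i), since the preceding filling phase has length $o(L)$. By (i), a single step changes $\vartheta$ by $o(1)$. This proves the claim.

By Lemma \ref{increment}, a waiting phase changes $U_g(x)$ by $o(1)$, and so does any single step. Since $U_{g_0}\to0$, induction shows that the $i$-th filling phase starts below its threshold, and that
\begin{equation}\label{mass}
U_{g_i}(p)\to t_1+\dots+t_i .
\end{equation}
The words $s$ that appear in Lemma \ref{increment} for the pair $\hat g_i,g_i$ lie within distance $O(\sqrt L)$ of $\hat g_i$. By (i), $h_{a^Lsp}(x)\to K_{\theta_i}(x)$ uniformly over these words. Thus
\[
\limsup_{L\to\infty}|U_{g_i}(x)-U_{g_{i-1}}(x)|\le CK_{\theta_i}(x),
\]
with $C$ independent of $x$. The harmonic functions $U_{g_i}-U_{g_{i-1}}$ form a normal family, and $K_{\theta_i}$ is minimal. So each of their limits is a multiple of $K_{\theta_i}$. By \eqref{mass} the multiple is $t_i$. We conclude that
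\begin{equation}\label{mixture}
U_{g_l}\longrightarrow\sum_{i=1}^lt_iK_{\theta_i}\qquad\text{locally uniformly on }M .
\end{equation}

\subsection*{End of the proof}
Let $j_\nu$ give the maximal term of $\G'(b'^\nu)$, and put $y_\nu=a'^{j_\nu}b'^\nu p$. By Theorem \ref{ratio}, $h_{y_\nu}\to K'_{b'^\infty}$. So this minimal function belongs to $\MB$. By \eqref{mixture}, the closure of its $\Gamma$-orbit contains every finite mixture of the $K_\theta$.

The map $\alpha\mapsto\int K_\theta\,d\alpha$ is continuous on the compact space $\Prob(I)$, by Proposition \ref{kernel}. It is injective, since its values at the points $a^jp$ are the moments $\int e^{\theta\ell j}d\alpha(\theta)$. Finitely supported measures are dense in $\Prob(I)$, so (1) and (2) follow. Up to this point we have used the metric only through Section 2.2 and Proposition \ref{green}. Hence (1) and (2) also hold for nearby metrics.

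For (3), recall that $j_\nu=O(\nu)$, and fix a subsequence along which $j_\nu/\nu$ converges. Choose $\nu=\nu(L)$ in this subsequence so large that $\nu/L\to\infty$ and the points
\[
z_L=a^Lg_ly_\nu=(a^La'^{j_\nu})(g_lb'^\nu)p\in\widetilde V\times\widetilde S
\]
satisfy $h_{z_L}\to\sum t_iK_{\theta_i}$. The first component of $z_L$ tends to the attracting point of $a$, because an $\langle a'\rangle$-orbit does not accumulate at the repelling point of $a$. The second component tends to the attracting point of $b$, because $g_lb'^\nu$ begins with $b^{q_0}$ and $\widetilde S$ is quasi-isometric to $\T$. The ratio of their distances from the base points has a limit that depends only on $\lim j_\nu/\nu$. So $z_L$ converges to a point $\zeta\in M(\infty)$ that is independent of the $\theta_i$ and the $t_i$. Since $\MB_\zeta$ is closed, (3) follows. This proves Theorem \ref{main}.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
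Choose distinct points $\theta_0,\theta_1,\dots$ in $I$. The map
\[
(t_i)_{i\ge1}\longmapsto\sum_{i\ge1}2^{-i}\big(t_iK_{\theta_i}+(1-t_i)K_{\theta_0}\big)
\]
embeds the Hilbert cube $[0,1]^{\mathbb N}$ in $\MB_\zeta$, and every compact metrizable space embeds in the Hilbert cube. The same holds at every point of the dense orbit $\Gamma\zeta$.

Since $\MB_\zeta$ is not a point, the identity has no continuous extension from $M\cup M(\infty)$ to $M\cup\MB$. A continuous extension in the other direction would send every $K_\theta$ to $\zeta$. But $K_\theta$ is the limit of $h_{\gamma_\nu p}$ for a $\theta$-typical sequence $\gamma_\nu=a^{j_\nu}b^\nu$. By \eqref{direction}, the ratios $j_\nu/\nu$ for the two endpoints of $I$ stay a positive distance apart. So these two sequences cannot both converge to $\zeta$.
\end{proof}

\end{document}
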